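# Semicircular averaging and regularity of crossed products by exact groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a countable exact group act on a unital separable exact $\mathcal Z$-stable C\*-algebra that has a trace. We prove that if the reduced crossed product is simple, then it is pure. It is purely infinite if there is no invariant trace, and otherwise it has stable rank one and strict comparison. No amenability of the group or of the action is assumed. The same holds for tracial selfless coefficient algebras and for twisted actions. The proof uses averages over semicircular elements, which resemble the unitary averages in Rørdam's averaging property for automorphisms.

## 1. Introduction

A *trace* means a tracial state, and $T(A)$ is the set of traces on $A$. We write $\precsim$ for Cuntz subequivalence and put $d_\tau(a)=\lim_n\tau(a^{1/n})$. A simple unital algebra has *strict comparison by traces* if positive matrices $a,b$ over it satisfy $a\precsim b$ whenever $d_\tau(a)<d_\tau(b)$ for every trace $\tau$. An algebra is *pure* if its Cuntz semigroup is almost unperforated and almost divisible [Wi].

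We use *selfless* only in the tracial sense. By Robert's theorems [Rob1, Rob2], a unital C\*-algebra is selfless exactly when it is simple and infinite-dimensional, has a unique trace, and has strict comparison by that trace.

A basic problem asks whether regularity of $A$ passes to a simple reduced crossed product $A\rtimes_r\Gamma$. In particular, one expects such a crossed product to be purely infinite or of stable rank one.

### Previous results

* For amenable groups acting on unital simple nuclear $\mathcal Z$-stable algebras, Szabó's equivariant $\mathcal Z$-stability conjecture [Sz] was proved by OpenAI (see [Ga]). Gardella [Ga] extended this to amenable *actions* of arbitrary countable groups. He also obtained invariant tracially central matrix algebras for tracially amenable actions, without simplicity or nuclearity.
* Gardella, Geffen, Kranz, Naryshkin and Vaccaro [GGKNV] proved pure infiniteness for outer, tracially amenable actions on simple $\mathcal Z$-stable algebras, for groups containing $F_2$ or, more generally, having weak paradoxical towers.
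* Pureness is known to pass to crossed products under Rokhlin-type hypotheses [PC]. Selflessness passes to tensor products with simple exact monotracial algebras [Oz] and through suitable finite-index inclusions [Vir]. It also holds for various crossed products in which the group supplies the required freeness; see for example [In, NC].

For nonamenable actions, equivariant $\mathcal Z$-stability fails, and the crossed product need not be $\mathcal Z$-stable [GL]. Moreover, an action of a nonamenable group with an invariant trace is never tracially amenable. We show that pureness and the dichotomy hold nevertheless.

### Results

**Theorem A.** *Let $\Gamma$ be a countable exact group. Let $A$ be a unital separable C\*-algebra with $T(A)\ne\emptyset$ that satisfies one of the following conditions.*

* **(Z)** *$A\cong A\otimes\mathcal Z$, and every normalized 2-quasitrace on $A$ is a trace.*
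* **(S)** *$A$ is selfless.*

*Let $B=A\rtimes_r\Gamma$ be the reduced crossed product by any action, possibly twisted by a $U(A)$-valued cocycle. If $B$ is simple, then $B$ is pure. Moreover:*

1. *If $A$ has no invariant trace, then $B$ is purely infinite.*
2. *If $A$ has an invariant trace, then $B$ has stable rank one and strict comparison by traces.*

The quasitrace condition is automatic when $A$ is exact [Ha]. In case (Z), $A$ need not be simple or nuclear, and its trace simplex is arbitrary.

**Corollary B.** *The conclusions of Theorem A hold for every outer action of a countable exact group on a unital simple separable exact $\mathcal Z$-stable C\*-algebra with a trace.*

For example, every outer action of such a group on $\mathcal Z$, on a UHF algebra or on an irrational rotation algebra has a reduced crossed product with stable rank one and strict comparison. In the theorem of [GGKNV], tracial amenability can be weakened to exactness of $\Gamma$ together with the absence of invariant traces, and no paradoxical towers are needed.

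**Corollary C.**

1. *A reduced twisted crossed product of a separable selfless C\*-algebra by a countable exact group is selfless if and only if it is simple and has a unique trace. In particular, it is selfless for every action with the strong averaging property of [R1].*
2. *Let $H$ be a countable C\*-simple group and $N$ a normal subgroup with $H/N$ exact. If $C_r^*(N)$ is selfless, then so is $C_r^*(H)$.*

Part 2 gives a positive answer, for this class of groups, to the question whether C\*-simplicity implies selflessness [STW, Problem XCI]. We do not settle that question in general. Nor do we treat nonexact groups or arbitrary pure coefficient algebras.

### Method

Following Popa, Rørdam [R1] studies the twisted averages $\frac1m\sum_k v_k\,y\,\alpha(v_k)^*$ with $v_k\in U(A)$. He controls them by splitting the problem in two. The finite part is handled by von Neumann algebra methods. On the remaining part, one small corner absorbs everything.

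We use his argument for Lemma 2.1. Our main proof has a similar two-part shape and uses averages over semicircular elements. These elements are constructed in the tracial ultrapower of $A$, and they are not required to be approximately invariant (Section 3). Combined with Dixmier averaging, they give comparison and approximation by invertibles modulo tracially small errors (Section 4). The errors are then absorbed in a small corner of $B$ (Sections 5 and 6).

Several other ideas are borrowed. Averaging Toeplitz isometries comes from Ozawa [Oz], comparison by circular elements from Haagerup–Thorbjørnsen [HT], and the spectral radius approach to stable rank from Dykema–Haagerup–Rørdam [DHR]. The use of the trace-kernel ideal goes back to Matui–Sato [MS]. Our central limit argument is in the spirit of Speicher [Sp].

## 2. Preliminaries

Throughout, $A$, $\Gamma$ and $B$ are as in Theorem A, and $B$ is simple. These hypotheses pass to $M_n(A)$ and $M_n(B)$.

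The algebra $B$ is generated by $A$ and unitaries $\lambda_g$ with
$$\lambda_1=1,\qquad \lambda_ga\lambda_g^*=\alpha_g(a),\qquad \lambda_g\lambda_h\in U(A)\lambda_{gh}.$$
Let $E:B\to A$ be the canonical expectation. Traces on $B$ restrict to invariant traces on $A$, and an invariant trace $\tau$ gives the trace $\tau\circ E$. So $T(B)\neq\emptyset$ exactly when $A$ has an invariant trace. Since $B$ is simple, $A$ has no nontrivial invariant ideals.

Fix a free ultrafilter $\omega$. Let $A_\omega\subset B_\omega$ be the norm ultrapowers, and set
$$J=\Big\{(a_n)\in A_\omega:\lim_\omega\sup_{\tau\in T(A)}\tau(a_n^*a_n)=0\Big\},\qquad q:A_\omega\to A^\omega=A_\omega/J .$$
Automorphisms of $A$ act on $A_\omega$, $J$ and $A^\omega$. The ideal $A\cap J$ is invariant and proper, hence zero, so we regard $A\subset A^\omega$. Put
$$\mathfrak B=\overline{\operatorname{span}}\,\{A_\omega\lambda_g:g\in\Gamma\}\subset B_\omega,\qquad \mathfrak J=\overline{\operatorname{span}}\,\{J\lambda_g:g\in\Gamma\}.$$
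Then $\mathfrak J$ is an ideal in the C\*-algebra $\mathfrak B$, and an approximate unit of $J$ is also one for $\mathfrak J$.

We use three standard facts about positive elements.

* If $a\le b+\varepsilon$, then $(a-\varepsilon)_+\precsim b$.
* If $a\precsim b$ and $\varepsilon>0$, then $(a-\varepsilon)_+=z^*bz$ for some $z$.
* (Glimm's lemma.) A nonzero hereditary subalgebra of a simple unital infinite-dimensional algebra contains, for every $n$, a family of $n$ orthogonal equivalent positive elements of norm one. Each of them has $d_\tau\le1/n$ for all traces $\tau$.

An *average* is a map $\mu(x)=\frac1m\sum_{i=1}^m u_i^*xu_i$ with $u_i\in U(B)$. We write $\mu^\dagger(x)=\frac1m\sum_i u_ixu_i^*$. Compositions of averages are averages. The next lemma is known (compare [HZ, NRS]); we prove it by the argument of [R1].

**Lemma 2.1.** *For self-adjoint $b\in B$, put $m(b)=\max_{\tau\in T(B)}\tau(b)$ if $T(B)\ne\emptyset$, and $m(b)=\min\operatorname{sp}(b)$ otherwise. For every $\varepsilon>0$ there is an average $\mu$ with $\mu(b)\le m(b)+\varepsilon$.*

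*Proof.* After adding a scalar, assume $\min\operatorname{sp}(b)=0$. If the claim fails, Hahn–Banach gives a state $\varphi$ with $\varphi(u^*bu)\ge m(b)+\varepsilon$ for all $u\in U(B)$. By Kaplansky density, this holds for all $u\in U(B^{**})$. It therefore suffices to find an average of $b$ in $B^{**}$ of norm less than $m(b)+\varepsilon$. We may treat the finite and the properly infinite summands separately.

On the finite summand, Dixmier's theorem averages $b$ arbitrarily close to its centre-valued trace, which has norm at most $m(b)$.

Let $z$ be the unit of the properly infinite summand, and let $p=z1_{[0,\varepsilon/2)}(b)$. The element $(\varepsilon/2-b)_+$ is full in $B$, so $z\precsim p^{\oplus n}$ for some $n$. Thus $p$ has no nonzero finite central part. So $p$ is properly infinite and $z-p\precsim p$. For such a projection, [R1, Lemma 2.16] says that the infimum of the norms of averages of $bz$ is at most $\|pbp\|$. This is at most $\varepsilon/2$. ∎

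## 3. Semicircular systems

Let $G\subset\operatorname{Aut}(A)$ be the countable group generated by the $\alpha_g$.

**Theorem 3.1.** *There are self-adjoint elements $x_k\in A^\omega$ $(k\in\mathbb N)$, unital inclusions of C\*-algebras $A\subset\mathcal N\subset\mathbb B(\mathcal H)$, isometries $t_{\theta,k}\in\mathbb B(\mathcal H)$ $(\theta\in G,\ k\in\mathbb N)$, and maps $\eta_{\theta,\theta'}:\mathcal N\to\mathcal N$ with the following properties.*

1. *$t_{\theta,k}^*\,y\,t_{\theta',l}=\delta_{kl}\,\eta_{\theta,\theta'}(y)$ for all $y\in\mathcal N$.*
2. *With $s_{\theta,k}=t_{\theta,k}+t_{\theta,k}^*$, there is a \*-homomorphism $\kappa:C^*(A,\{s_{\theta,k}\})\to A^\omega$ that fixes $A$ and sends $s_{\theta,k}$ to $\theta(x_k)$.*

By (1), the twisted averages $\frac1m\sum_{k\le m}s_{\theta,k}\,y\,s_{\theta',k}$ converge in norm to $\eta_{\theta,\theta'}(y)$. In contrast to [R1], we do not need the limit to vanish for $\theta\neq\theta'$. What matters is that the map $\eta_{\theta,\theta'}$ in (1) does not depend on $k$.

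### 3.1. Case (Z)

The commutant in $A^\omega$ of any separable subset contains a unital copy of $M_4$; see [CETWW, Proposition 2.3] and reindex. So we can choose inductively unital copies $M^{(j)}$ of $M_4$ such that $A$ and the $G$-invariant algebras
$$C_j=C^*(\theta(M^{(j)}):\theta\in G)\qquad(j\in\mathbb N)$$
commute pairwise. We call the $C_j$ *blocks*, and put $C=C^*(A,C_1,C_2,\dots)$.

In Lemmas 3.2 and 3.3, $\tau$ is an arbitrary extremal trace of $C$. Its GNS closure is a factor generated by commuting subalgebras, which must then be factors. Hence **$\tau$ is multiplicative across $A$ and distinct blocks**. Also, $\tau\circ\theta$ restricts to the normalized trace on each $M^{(j)}$.

**Lemma 3.2.** *Let $r\ge1$. The algebra generated by any $2^r$ blocks contains self-adjoint elements $\gamma_1,\dots,\gamma_r$, with norms bounded in terms of $r$, such that for all $\tau$ and all $\theta,\theta'\in G$:*

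* *$\tau(\theta(\gamma_i))=0$ and $\tau(\theta(\gamma_i)^2)=1$;*
* *$\tau(\theta(\gamma_i)\theta'(\gamma_i))$ does not depend on $i$;*
* *$|\tau(\theta(\gamma_i)\theta'(\gamma_j))|\le2^{1-r}$ for $i\ne j$.*

*Proof.* In the $l$-th copy of $M_4$ take a rank-one projection $p_l$, and put $z_l=(4p_l-1)/\sqrt3$. Every $\theta(z_l)$ has mean $0$ and variance $1$, and
$$\phi_l:=\tau(\theta(z_l)\theta'(z_l))=\tfrac13\big(16\,\tau(\theta(p_l)\theta'(p_l))-1\big)\in[-\tfrac13,1].$$
Let $(\epsilon_{il})$ be a Hadamard matrix of order $2^r$, and set
$$\gamma_i=2^{-r/2}\sum_l\epsilon_{il}\prod_{l'\ne l}z_{l'}.$$
By multiplicativity, $\tau(\theta(\gamma_i))=0$ and
$$\tau(\theta(\gamma_i)\theta'(\gamma_j))=2^{-r}\sum_l\epsilon_{il}\epsilon_{jl}\prod_{l'\ne l}\phi_{l'} .$$
This gives the first two assertions.

If $i\neq j$, then $\sum_l\epsilon_{il}\epsilon_{jl}=0$, so we may subtract $\prod_{l'}\phi_{l'}$ from each product. Since $1-\phi_l\le2(1-|\phi_l|)$, the absolute value is at most
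$$2^{1-r}\sum_l(1-|\phi_l|)\prod_{l'\ne l}|\phi_{l'}|.$$
The sum is the probability that exactly one of a family of independent events occurs, so it is at most $1$. ∎

Now fix $r$, a nonempty finite set $F\subset G$, and a large integer $m$. Each choice below uses new blocks.

For each $k\le m$, choose $\gamma_{k,1},\dots,\gamma_{k,r}$ as in Lemma 3.2.

For each pair $k<l\le m$, take one block for every $(\theta,\theta')\in F^2$. In its copy of $M_4$, consider the self-adjoint unitaries
$$Z_{\theta,\theta'}=\begin{pmatrix}1&0\\0&-1\end{pmatrix}\otimes1,\qquad H_{\theta,\theta'}=\frac1{\sqrt2}\begin{pmatrix}1&1\\1&-1\end{pmatrix}\otimes1 .$$
They satisfy $\operatorname{tr}(ZHZH)=0$. Define self-adjoint unitaries
$$v_{kl}=\prod_{(\theta,\theta')\in F^2}\theta^{-1}(Z_{\theta,\theta'}),\qquad v_{lk}=\prod_{(\theta,\theta')\in F^2}\theta'^{-1}(H_{\theta,\theta'}).$$
Then
$$\tau\big(\theta(v_{kl})\,\theta'(v_{lk})\,\theta(v_{kl})\,\theta'(v_{lk})\big)=0\qquad(\theta,\theta'\in F),\tag{3.1}$$
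because the block indexed by $(\theta,\theta')$ contributes the factor $0$. By traciality, (3.1) also holds for $k>l$.

Finally, define self-adjoint elements
$$u_k=\prod_{l\ne k}v_{kl},\qquad y_i=m^{-1/2}\sum_{k=1}^m\gamma_{k,i}\,u_k\quad(i\le r).$$
Their covariances are
$$\tau(\theta(y_i)\theta'(y_j))=\frac1m\sum_k\tau(\theta(\gamma_{k,i})\theta'(\gamma_{k,j}))\;\tau(\theta(u_k)\theta'(u_k)).\tag{3.2}$$
For $i\ne j$, this has modulus at most $2^{1-r}$. For $i=j$, it is a real positive semidefinite kernel $\rho_\tau(\theta,\theta')$ on $G$. This kernel equals $1$ on the diagonal and does not depend on $i$.

**Lemma 3.3.** *Fix $r$, $F$, elements $\theta_1,\dots,\theta_n\in F$ and indices $i_1,\dots,i_n\le r$. As $m\to\infty$, uniformly in $\tau$,*
$$\tau\big(\theta_1(y_{i_1})\cdots\theta_n(y_{i_n})\big)=\sum_{\pi\in NC_2(n)}\ \prod_{\{a,b\}\in\pi}\tau\big(\theta_a(y_{i_a})\theta_b(y_{i_b})\big)+o(1).$$
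*Here $NC_2(n)$ is the set of noncrossing pair partitions of $\{1,\dots,n\}$.*

*Proof.* The left side equals
$$m^{-n/2}\sum_{k_1,\dots,k_n}\tau\Big(\prod_a\theta_a(\gamma_{k_a,i_a})\Big)\,\tau\Big(\prod_a\theta_a(u_{k_a})\Big).$$
A term vanishes if some index occurs exactly once. The remaining terms in which some index occurs at least three times contribute $O(m^{-1/2})$ in total.

So consider a pair partition $\pi$ with distinct labels $k_V$, $V\in\pi$. The first trace factors over the pairs, and each factor has modulus at most $1$. By (3.2), and because noninjective labellings form a proportion $O(1/m)$ of all labellings, it suffices to show that
$$\Big|\tau\Big(\prod_a\theta_a(u_{k_a})\Big)-1_{\pi\in NC_2(n)}\prod_{V=\{a,b\}\in\pi}\tau\big(\theta_a(u_{k_V})\theta_b(u_{k_V})\big)\Big|\tag{3.3}$$
tends to $0$ on average over the injective labellings, uniformly in $\tau$.

For $V=\{a,b\}$, put $\phi_V(k,l)=\tau(\theta_a(v_{kl})\theta_b(v_{kl}))\in[-1,1]$. Let
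$$\Omega=\prod_{V\in\pi}\ \prod_{l\text{ not a label}}\phi_V(k_V,l).$$
The first trace in (3.3) equals $\Omega\prod_{\{V,W\}}I_{VW}$. Here $\{V,W\}$ runs over the two-element subsets of $\pi$, and $I_{VW}$ is the trace of the product, in order of position, of the four letters
$$\theta_a(v_{k_Vk_W})\ \ (a\in V),\qquad \theta_c(v_{k_Wk_V})\ \ (c\in W).$$
The product over $V$ in (3.3) equals $\Omega\prod_{\{V,W\}}\phi_V(k_V,k_W)\phi_W(k_W,k_V)$.

Fix $0<\delta<1$. Call $l$ *bad* for $(V,k)$ if $|\phi_V(k,l)|<1-\delta$. There are three kinds of labellings.

*(a) Some $(V,k_V)$ has more than $\sqrt m$ bad indices.* Then (3.3) is at most $2|\Omega|\le2(1-\delta)^{\sqrt m-n}$.

*(b) Case (a) fails, but some $k_W$ is bad for some $(V,k_V)$ with $V\ne W$.* These labellings form a proportion $O(m^{-1/2})$ of all labellings.

*(c) Neither (a) nor (b) holds.* For $V=\{a,b\}$ and $W\ne V$, let $\epsilon_{VW}$ be the sign of $\phi_V(k_V,k_W)$. Then
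$$\|\theta_b(v_{k_Vk_W})-\epsilon_{VW}\,\theta_a(v_{k_Vk_W})\|_{2,\tau}^2\le2\delta .$$
Make this replacement in $I_{VW}$, both for $V$ and for $W$. The error is at most $2\sqrt{2\delta}$. If $V$ and $W$ cross, the resulting trace is $0$ by (3.1). If they do not cross, the self-adjoint unitaries cancel and the result is $\epsilon_{VW}\epsilon_{WV}$. This is within $2\delta$ of $\phi_V(k_V,k_W)\phi_W(k_W,k_V)$. Hence (3.3) is $O(\sqrt\delta)$, with a constant depending only on $n$.

Let $m\to\infty$ and then $\delta\to0$. ∎

*Proof of Theorem 3.1 in case (Z).* Let $\mathcal P$ be the compact set of real positive semidefinite kernels on $G$ with diagonal $1$. For $\rho\in\mathcal P$, choose vectors $\xi_\theta$ in a Hilbert space $K_\rho$ with $\langle\xi_\theta,\xi_{\theta'}\rangle=\rho(\theta,\theta')$. Let $\ell_\rho(\cdot)$ denote the creation operators on the full Fock space of $K_\rho\otimes\ell^2(\mathbb N)$. Represent $A$ faithfully and put
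$$\mathcal N=A\otimes\ell^\infty(\mathcal P),\qquad t_{\theta,k}=1\otimes\bigoplus_{\rho\in\mathcal P}\ell_\rho(\xi_\theta\otimes\delta_k).$$
Then (1) holds, where $\eta_{\theta,\theta'}$ is multiplication by the function $\rho\mapsto\rho(\theta,\theta')$.

Choose finite sets $F_r$ increasing to $G$. For each $r$, construct $y_1^{(r)},\dots,y^{(r)}_r$ as above, with $m$ so large that the error in Lemma 3.3 is at most $1/r$ for all words of length at most $r$.

Let $(\tau_r)$ be any sequence of extremal traces of $C$. Every subsequence has a further subsequence along which $\tau_r|_A\to\sigma$ and $\rho_{\tau_r}\to\rho$, for some $\sigma$ and $\rho$. Along it, by Lemma 3.3 and the free Wick formula, the joint moments of $A$ and the $\theta(y_k^{(r)})$ converge to those of $A$ and the $s_{\theta,k}$ in the state $\sigma\otimes(\text{vacuum at }\rho)$.

Put $x_k^{(r)}=\chi(y_k^{(r)})$ for $k\le r$, where $\chi(t)=\max(-3,\min(t,3))$, and put $x_k^{(r)}=0$ for $k>r$. For all $p,p'\in\mathbb N$,
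$$\limsup_r\tau_r\big(\theta(y_k^{(r)}-x_k^{(r)})^{2p}\big)\le3^{-2p'}\limsup_r\tau_r\big(\theta(y_k^{(r)})^{2p+2p'}\big)\le2^{2p}(2/3)^{2p'}.$$
So the left side is $0$. By Hölder's inequality, the $x_k^{(r)}$ have the same limiting moments as the $y_k^{(r)}$.

Let $P$ be a noncommutative polynomial with coefficients in $A$ and variables indexed by $G\times\mathbb N$. Write $P(x)$ for its value at $(\theta(x_k))$ and $P(s)$ for its value at $(s_{\theta,k})$. We have shown that
$$\limsup_r\ \sup_{\tau\in T(C)}\tau\big(|P(x^{(r)})|^{2p}\big)\le\|P(s)\|^{2p},$$
since the supremum is attained at an extremal trace.

It is enough to consider countably many $P$ and $p$. Kirchberg's $\varepsilon$-test [KR, Lemma 3.1] therefore gives self-adjoint $x_k\in A^\omega$ with
$$\tau(|P(x)|^{2p})\le\|P(s)\|^{2p}$$
for all $P$, all $p$, and all limit traces $\tau=\lim_\omega\tau_n$ with $\tau_n\in T(A)$. The GNS representations of the limit traces are jointly faithful on $A^\omega$. Letting $p\to\infty$ gives $\|P(x)\|\le\|P(s)\|$, which is (2). ∎

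### 3.2. Case (S)

Let $\tau$ be the trace of $A$ and put $Q=\pi_\tau(A)''$. This is a II$_1$ factor, and $A^\omega=Q^\omega$ by [KR, Theorem 3.3]. Choose representatives $\beta_i\in G$ $(i\in I)$ for the image of $G$ in $\operatorname{Out}(Q)$. For $\theta\in G$, write $\theta=\operatorname{Ad}w_\theta\circ\beta_{i(\theta)}$ with $w_\theta\in U(Q)$.

We use the following special case of Popa's theorem [Po, Theorem 0.1(a)].

> Let $Q_0\subset M$ be II$_1$ factors such that $\Delta=Q_0'\cap M$ is finite-dimensional. Let $X\subset M^\omega\ominus\Delta$ be a $\|\cdot\|_2$-separable subspace. Then there is a diffuse abelian von Neumann subalgebra $\mathcal A\subset Q_0^\omega$ such that $E_\Delta(a_1z_1\cdots a_pz_p)=0$ whenever the $a_j\in\mathcal A$ have trace zero, $z_1,\dots,z_{p-1}\in X$ and $z_p\in X\cup\{1\}$.

Since $E_\Delta$ is $\Delta$-bimodular, we may also allow $z_p\in X+\Delta$.

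Take finitely many representatives $\beta_1,\dots,\beta_n$, and a $\|\cdot\|_2$-separable von Neumann algebra $Q_1$ with $Q\subset Q_1\subset Q^\omega$. Let $M=M_n(Q)$ and
$$Q_0=\{\operatorname{diag}(\beta_1(y),\dots,\beta_n(y)):y\in Q\}.$$
The $\beta_i$ are distinct in $\operatorname{Out}(Q)$, so $\Delta$ consists of the diagonal scalar matrices. Apply Popa's theorem to
$$X=\operatorname{span}\{e_{ij}\otimes y:\ y\in Q_1,\text{ and } i\ne j\text{ or }\tau(y)=0\},$$
and identify $Q_0^\omega$ with $Q^\omega$. Taking $z_j=e_{i_ji_{j+1}}\otimes y_j$ with $i_{p+1}=i_1$, we get
$$\tau\big(\beta_{i_1}(a_1)y_1\cdots\beta_{i_p}(a_p)y_p\big)=0$$
for trace-zero $a_j\in\mathcal A$ and $y_j\in Q_1$, provided that $\tau(y_j)=0$ whenever $j<p$ and $i_j=i_{j+1}$. Hence $Q_1,\beta_1(\mathcal A),\dots,\beta_n(\mathcal A)$ are free.

Choose a standard semicircular element in $\mathcal A$, add its $n$ images to $Q_1$, and repeat. A diagonal argument over finite subsets of $I$ gives $x_k\in Q^\omega$ such that $(\beta_i(x_k))_{i\in I,k\in\mathbb N}$ is a free semicircular family that is free from $Q$.

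Form the reduced free product of $(Q,\tau)$ with the C\*-algebra generated by the creation operators $\ell_{i,k}$ of an orthonormal family, in its vacuum state. There, $\ell_{i,k}^*\,y\,\ell_{j,l}=\delta_{ij}\delta_{kl}\tau(y)$ for $y\in Q$. Put $\mathcal N=Q$ and $t_{\theta,k}=w_\theta\ell_{i(\theta),k}w_\theta^*$. Then (1) holds with
$$\eta_{\theta,\theta'}(y)=\delta_{i(\theta),i(\theta')}\,\tau(w_\theta^*yw_{\theta'})\,w_\theta w_{\theta'}^* .$$
The families $(A,s_{\theta,k})$ and $(A,\theta(x_k))$ have the same joint moments, and the trace on $Q^\omega$ is faithful. This gives (2) and completes the proof of Theorem 3.1. ∎

## 4. Averaging in the crossed product

For $x\in B$, put $x_{g,h}=E(\lambda_g^*x\lambda_h)$. The map $x\mapsto[x_{g,h}]$ is a faithful representation of $B$ on $\mathcal K=\ell^2(\Gamma)\otimes\mathcal H$. Applying $E$ coordinatewise defines $x_{g,h}\in A_\omega$ for $x\in B_\omega$.

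Exactness of $\Gamma$ is used only in the following form of operator norm localization (compare [Sa]).

**Lemma 4.1.** *If $x=\sum_{g\in K}a_g\lambda_g$ with $K$ finite and $a_g\in A_\omega$, then*
$$\|x+\mathfrak J\|\le\sup_{\Lambda\subset\Gamma\text{ finite}}\big\|[q(x_{g,h})]_{g,h\in\Lambda}\big\|.$$

*Proof.* Let $0<\delta<1/|K|$. By exactness [BO, Theorem 5.1.6], there are a finite set $\Lambda$ and nonnegative unit vectors $\zeta_g\in\ell^2(\Gamma)$, supported in $\Lambda^{-1}g$, such that $1-\langle\zeta_g,\zeta_h\rangle\le\delta$ whenever $gh^{-1}\in K$.

Suppose first that all $a_g$ lie in $A$. Put $D_r=\operatorname{diag}_g(\zeta_g(r))$ for $r\in\Gamma$. Then $\sum_rD_r^2=1$, and
$$\sum_rD_rxD_r=[\langle\zeta_g,\zeta_h\rangle x_{g,h}]$$
is within $\delta|K|\,\|x\|$ of $x$. Its norm is at most the supremum of the norms of the compressions of $x$ to the sets $\Lambda r$.

These compressions all have the same norm. Indeed, writing $\lambda_{gr}=\lambda_g\lambda_rv_g$ with $v_g\in U(A)$ gives $x_{gr,hr}=v_g^*\alpha_r^{-1}(x_{g,h})v_h$. Therefore
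$$(1-\delta|K|)\,\|x\|\le\big\|[x_{g,h}]_{g,h\in\Lambda}\big\|.$$

The set $\Lambda$ does not depend on the coefficients, so this inequality also holds for $a_g\in A_\omega$. Apply it to $(1-e)x$, where $e$ runs through an approximate unit of $J$. The left side is at least $(1-\delta|K|)\|x+\mathfrak J\|$. The right side tends to $\|[q(x_{g,h})]_{g,h\in\Lambda}\|$, because $\operatorname{diag}_g(\alpha_g^{-1}(e))$ is an approximate unit of $M_\Lambda(J)$. Let $\delta\to0$. ∎

**Proposition 4.2.** *There are a C\*-algebra $D$ with $B\subset D\subset\mathbb B(\mathcal K)$, a unital completely positive map $\Phi:D\to D$, and isometries $T_k\in\mathbb B(\mathcal K)$ such that*
$$T_k^*\,d\,T_l=\delta_{kl}\Phi(d)\qquad(d\in D).\tag{4.1}$$
*Moreover, the canonical map $B\to\mathfrak B/\mathfrak J$ extends to a \*-homomorphism*
$$\Pi:\mathcal S:=C^*(B,\{T_k+T_k^*\})\to\mathfrak B/\mathfrak J .$$

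*Proof.* Let $D$ be the norm closure of the set of bounded matrices $[d_{g,h}]$ that have entries in $\mathcal N$ and vanish for $gh^{-1}$ outside some finite set. Put $T_k=\operatorname{diag}_g(t_{\alpha_g^{-1},k})$. Theorem 3.1(1) gives (4.1), with $\Phi(D)\subset D$.

Lift $x_k$ to a self-adjoint element $\tilde x_k\in A_\omega$. Let $P$ be a \*-polynomial in elements of $A$, the $\lambda_g$, and self-adjoint variables indexed by $\mathbb N$. The matrix entries of $P(T+T^*)$ lie in the domain of $\kappa$, and
$$\kappa\big(P(T+T^*)_{g,h}\big)=q\big(P(\tilde x)_{g,h}\big).$$
Indeed, this holds for the generators, and the matrix products involved are finite sums. Since $\kappa$ is completely contractive, Lemma 4.1 gives $\|P(\tilde x)+\mathfrak J\|\le\|P(T+T^*)\|$. ∎

We have little information about $\Phi$. The next lemma lets us compose it with Dixmier averages, which will be enough.

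**Lemma 4.3.** *Let $\mu$ and $\nu$ be averages.*

1. *There are $L,R\in\mathbb B(\mathcal K)$ with $L+R^*\in\mathcal S$ such that, for $d\in D$,*
$$L^*dL=\nu^\dagger\Phi\mu(d),\qquad R^*dR=\mu^\dagger\Phi\nu(d),\qquad L^*dR=0.$$
2. *There are isometries $V_1,V_2$ with $V_i+V_i^*\in\mathcal S$ and $V_i^*dV_j=\delta_{ij}\,\mu^\dagger\Phi\mu(d)$ for $d\in D$.*

*Proof.* Let $\mu$ and $\nu$ be given by $u_1,\dots,u_m$ and $v_1,\dots,v_n$. For each pair $(a,b)$, take two new isometries $T,T'$ from the sequence $(T_k)$, and put
$$l_{ab}=(T+iT')/\sqrt2,\qquad r_{ab}=(T-iT')/\sqrt2 .$$
Together, these isometries again satisfy (4.1), and $l_{ab}+r_{ab}^*\in\mathcal S$. For (1), take
$$L=(mn)^{-1/2}\sum_{a,b}u_al_{ab}v_b^*,\qquad R=(mn)^{-1/2}\sum_{a,b}v_br_{ab}u_a^* .$$
For (2), take $\nu=\mu$ and form $(L+R)/\sqrt2$ twice, using disjoint sets of indices. ∎

For $a,b\in B_+$, write $a\lhd b$ if $b\ne0$ and one of the following holds:

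* $T(B)\neq\emptyset$ and $\sup_{\tau\in T(B)}d_\tau(a)<\inf_{\tau\in T(B)}d_\tau(b)$;
* $T(B)=\emptyset$ and $a$ is not invertible.

**Proposition 4.4.** *If $a\lhd b$, then $a\precsim b$ in $\mathcal S$, and hence in $\mathfrak B/\mathfrak J$.*

*Proof.* Let $a_0=(a-\varepsilon)_+$, and choose a positive contraction $f\in C^*(a)$ with $fa_0=a_0$. We claim that there are a positive contraction $h\in C^*(b)$, averages $\mu,\nu$ and numbers $0<c_1<c_2$ with
$$\nu(f^2)\le c_1^2,\qquad\mu(h^2)\ge c_2^2 .$$
If there are traces, take $h=(b/\|b\|)^{1/n}$. For large $n$, compactness of $T(B)$ gives $\min_\tau\tau(h^2)>\sup_\tau d_\tau(a)\ge\max_\tau\tau(f^2)$. If there are no traces, take $h=b/\|b\|$, so that $1\in\operatorname{sp}(h^2)$ and $0\in\operatorname{sp}(f^2)$. In both cases, Lemma 2.1 applied to $f^2$ and to $-h^2$ proves the claim.

Take $L,R$ from Lemma 4.3(1), and put $z=L+R^*\in\mathcal S$. Then $L^*h^2L\ge c_2^2$ and $\|R^*f\|\le c_1$. If $f\xi=\xi$, it follows that
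$$\|hz\xi\|\ge\|hL\xi\|-\|R^*f\xi\|\ge(c_2-c_1)\|\xi\|.$$
Thus $(c_2-c_1)^2a_0\le a_0^{1/2}z^*h^2za_0^{1/2}$. So $a_0\precsim b$ in $\mathcal S$ for every $\varepsilon>0$. ∎

**Proposition 4.5.** *Suppose $T(B)\ne\emptyset$. Let $x\in B$ be a contraction, and let $0<\rho<1$ satisfy $\max_\tau\tau(x^*x)<\rho^2$. Then there is a unitary $U\in\mathcal S$, which is a product of two exponentials, such that $xU$ has spectral radius at most $\rho$.*

*Proof.* Two successive applications of Lemma 2.1 give an average $\mu$ with $\mu(x^*x)\le\rho^2$ and $\mu(xx^*)\le\rho^2$. Take $V_1,V_2$ from Lemma 4.3(2), and put $\Psi=\mu^\dagger\Phi\mu$. Then $\Psi^n(x^*x)\le\rho^2$ and $\Psi^n(xx^*)\le\rho^2$ for all $n\ge1$.

Let $P_j$ be the projection onto the closed span of $DV_j\mathcal K$, and put $Q_j=1-P_j$. These projections commute with $D$, and $P_1P_2=0$. For $\xi\in Q_j\mathcal K$ we have $V_j^*\xi=0$ and
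$$\langle dV_j^n\xi,V_j^m\xi\rangle=\delta_{nm}\langle\Psi^n(d)\xi,\xi\rangle\qquad(d\in D).\tag{4.2}$$
Also $V_j^n\xi=p_n(V_j+V_j^*)\xi$, where the $p_n$ are the orthonormal polynomials of the semicircle law on $[-2,2]$.

Let $\varphi$ be the distribution function of that law, and put $u_j=\exp(2\pi i\,\varphi(V_j+V_j^*))\in\mathcal S$. The function $e^{2\pi i\varphi}$ has mean zero. So for $\xi\in Q_j\mathcal K$,
$$u_j\xi=\sum_{n\ge1}c_nV_j^n\xi,\qquad u_j^*\xi=\sum_{n\ge1}\bar c_nV_j^n\xi,\qquad\text{where }\sum_{n\geq 1}|c_n|^2=1 .$$
Together with (4.2), this gives
$$u_jQ_j=P_ju_jQ_j,\qquad\|xu_1Q_1\|\le\rho,\qquad\|Q_2u_2x\|\le\rho .$$

Put $U=u_1u_2$. Write $(xU)^n=w_1\cdots w_{2n}$, where $w_j=xu_1$ for odd $j$ and $w_j=u_2$ for even $j$. Read the indices of $P$ and $Q$ modulo $2$, and expand each letter as $w_jQ_j+w_jP_j$. Since $P_jw_{j+1}Q_{j+1}=0$, we obtain
$$(xU)^n=\sum_{m=0}^{2n}(w_1Q_1)\cdots(w_mQ_m)\,(w_{m+1}P_{m+1})\cdots(w_{2n}P_{2n}).$$

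Consider the $m$-th term. Every odd $j\le m$ contributes a factor $xu_1Q_1$, of norm at most $\rho$. For every odd $j\ge m+3$, the $x$ in $w_j$ occurs in a segment $P_1u_2P_2x=P_1u_2xP_2$. This segment has norm at most $\rho$ because $P_1\le Q_2$, and these segments are disjoint. At most one odd index is left out. Hence $\|(xU)^n\|\le(2n+1)\rho^{n-1}$. ∎

## 5. Absorbing the errors

Call $e\in A_+$ *$\gamma$-small* if $\sup_{\tau\in T(A)}d_\tau(e)<\gamma$. Suppose that $(e_n)\subset A_+$ represents an element of $J$, and that $\chi\geq 0$ is continuous and vanishes near $0$. By Chebyshev's inequality, for every $\gamma>0$ the element $\chi(e_n)$ is $\gamma$-small for $\omega$-almost all $n$.

If $a\lhd b$ and $\delta>0$, Proposition 4.4 gives $z\in\mathfrak B$ and a self-adjoint $j\in\mathfrak J$ with
$$\|a-z^*bz-j\|<\delta.\tag{5.1}$$

**Lemma 5.1.** *For every nonzero $b\in B_+$ there is $\gamma>0$ such that $e\precsim b$ in $B$ for all $\gamma$-small $e\in A_+$.*

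*Proof.* We first find a nonzero $a'\in A_+$ with $a'\precsim b$. In both cases (Z) and (S), $A$ contains a unital simple infinite-dimensional subalgebra. Also $\inf_\tau d_\tau(b)>0$ if $B$ has traces. So Glimm's lemma gives $a\in A_+$ of norm one with $a\lhd b$.

Take $z,j$ as in (5.1) with $\delta=1/8$. Choose a positive contraction $f\in J$ with $\|(1-f)j\|<1/8$. The element $(1-f)a(1-f)\in A_\omega$ has norm at least $\|q(a)\|=1$, and it lies within $1/4$ of $(1-f)z^*bz(1-f)$. Passing to a suitable coordinate, we get $a_1\in A_+$ and $z_1\in B$ with $\|a_1\|>1/2$ and $\|a_1-z_1^*bz_1\|<1/2$. Put $a'=(a_1-1/2)_+$.

In case (S), take $\gamma=d_\tau(a')$ and use strict comparison in $A$.

In case (Z), the semigroup $\operatorname{Cu}(A)$ is almost unperforated and almost divisible [R3, Wi]. Let $a''=(a'-\|a'\|/2)_+$. Since $A$ has no nontrivial invariant ideals, finitely many translates $\alpha_{g_1}(a''),\dots,\alpha_{g_n}(a'')$ generate $A$ as an ideal. Choose $y\in\operatorname{Cu}(A)$ with $ny\le[a']$ and $[a'']\le(n+1)y$, and put $x=\sum_i\alpha_{g_i}(y)$. Then $[1]\le mx$ in $\operatorname{Cu}(A)$ for some $m$, while $x=ny\le[b]$ in $\operatorname{Cu}(B)$.

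Let $e$ be $\frac1{m+1}$-small. Quasitraces on $A$ are traces, so almost unperforation gives $(m+1)[e]\le[1]$ by [ERS, Proposition 6.2]. Thus $(m+1)[e]\le mx$, and almost unperforation gives $[e]\le x$. Hence $e\precsim b$ in $B$. ∎

**Proposition 5.2.** *If $a\lhd b$, then $a\precsim b$ in $B$.*

*Proof.* We first find orthogonal positive elements $b_1,c\in\overline{bBb}$ with $c\ne0$ and $a\lhd b_1$. If there are no traces, any two nonzero orthogonal positive elements will do. Otherwise, choose a positive contraction $h\in C^*(b)$ and $\delta_0>0$ with
$$\min_\tau\tau(h^2)>\sup_\tau d_\tau(a)+2\delta_0 .$$
By Glimm's lemma and functional calculus, there are positive contractions $c_0,c\in\overline{bBb}$ with $c_0c=c\ne0$ and $\tau(c_0)\le\delta_0$ for all $\tau$. Put $b_1=(1-c_0)h^2(1-c_0)$. Then $b_1c=0$ and $d_\tau(b_1)\ge\tau(b_1)\ge\tau(h^2)-2\delta_0$, as required.

Let $\gamma$ be given by Lemma 5.1 for $c$. Fix $\delta>0$, and take $z,j$ as in (5.1) for the pair $a\lhd b_1$. Choose a positive contraction $f\in J$ with $\|j-fjf\|<\delta$. Then
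$$a\le z^*b_1z+(\|j\|f^2-\delta)_++3\delta .$$
A suitable coordinate gives $a\le z_1^*b_1z_1+e+4\delta$, where $z_1\in B$ and $e\in A_+$ is $\gamma$-small. Hence
$$(a-4\delta)_+\precsim b_1\oplus e\precsim b_1\oplus c\precsim b.$$
Let $\delta\to0$. ∎

**Proof of Theorem A(1).** Apply Proposition 5.2 in $M_2(B)$ to $1\oplus0$ and $b\oplus0$. It gives $1\precsim b$ for every nonzero $b\in B_+$. Since $B\neq\mathbb C$, it is purely infinite, and in particular pure. ∎

## 6. Stable rank one

From now on, assume $T(B)\ne\emptyset$. All traces on $B$ are faithful, so $B$ is finite. Write $\overline{GL}(B)$ for the norm closure of the invertible elements.

**Lemma 6.1.** *Let $e,f,h\in B$ be positive contractions with $fh=h$ and $2\sup_\tau d_\tau(e)<\inf_\tau d_\tau(h)$. If $j\in B$ satisfies $ej=j=je$, then $(1+j)(1-f)\in\overline{GL}(B)$.*

*Proof.* Put $k=(1-f)+e$ and $b_n=(1/n-k)_+$. In the GNS closure of a trace $\tau$, the kernel projection of $k$ is $1_{\{1\}}(f)\wedge1_{\{0\}}(e)$. Therefore $d_\tau(b_n)\ge d_\tau(h)-d_\tau(e)$, and so $e\lhd b_n$.

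By Proposition 5.2, there is $w_n\in b_n^{1/2}B$ with $w_n^*w_n=(e-1/n)_+$. It satisfies $w_n^*kw_n\le1/n$. Thus $w=(w_n)\in B_\omega$ satisfies
$$w^*w=e,\qquad ew=0,\qquad fw=w .$$

It follows that $\overline{eBe}$ and $w$ generate a copy of $M_2(\overline{eBe})$, in which $w=e^{1/2}\otimes e_{21}$. After adjoining a unit, the element $Y_\delta=1+j-ww^*+\delta(w^*-w)$ corresponds to
$$\begin{pmatrix}1+j&\delta e^{1/2}\\-\delta e^{1/2}&1-e\end{pmatrix}.$$
The entries commute, and the determinant is $(1+j)(1-e)+\delta^2e=1-e+\delta^2e$. So $Y_\delta$ is invertible for $\delta>0$, and $Y_0\in\overline{GL}(B_\omega)$.

Since $w^*(1-f)=0$, we have $(1+j)(1-f)=Y_0(1-f)$. This lies in $\overline{GL}(B_\omega)$, because $1-f$ is positive. Passing to coordinates shows that it lies in $\overline{GL}(B)$. ∎

**Proposition 6.2.** *$B$ has stable rank one.*

*Proof.* Suppose not. By [R2, Theorem 2.6], there is $x\in B$ with $\|x\|=\operatorname{dist}(x,GL(B))=1$. Since $B$ is finite, $x^*x$ is not invertible. In particular $1-x^*x\ne0$, so $\max_\tau\tau(x^*x)<1$.

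Choose $0<\rho<r<r'<1$ with $\max_\tau\tau(x^*x)<\rho^2$, and take $U$ from Proposition 4.5. The element
$$x-rU^*=-r\,(1-r^{-1}xU)\,U^*$$
is a product of exponentials in $\mathcal S$. Its image under $\Pi$ therefore lifts to an invertible element $v\in\mathfrak B$. Lift $\Pi(U^*)$ to a contraction $y\in\mathfrak B$. Then $j=v^{-1}(x-ry-v)$ lies in $\mathfrak J$, and $\|x-v(1+j)\|\le r$.

Since $0\in\operatorname{sp}(x^*x)$, there are positive contractions $f,h\in C^*(1,x^*x)$ with $fh=h\neq0$ and $\|xf\|<1-r'$. Put $\gamma=\frac12\inf_\tau d_\tau(h)>0$.

Using an approximate unit of $J$, choose a positive contraction $e'\in J$ and $\delta>0$ such that $e_0=(e'-2\delta)_+$ satisfies
$$\|x-v(1+e_0je_0)\|<r'.$$
Let $\chi:[0,1]\to[0,1]$ be continuous, equal to $0$ on $[0,\delta]$ and to $1$ on $[2\delta,1]$. Take a suitable coordinate of $v$, of $e_0je_0$ and of $\chi(e')$. This gives $v_1\in GL(B)$, $j_1\in B$ and a $\gamma$-small positive contraction $e\in A$ with
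$$ej_1=j_1=j_1e,\qquad\|x-v_1(1+j_1)\|<r' .$$
By Lemma 6.1, $v_1(1+j_1)(1-f)\in\overline{GL}(B)$. Its distance from $x$ is at most $r'+\|xf\|<1$, a contradiction. ∎

## 7. Strict comparison, pureness and the corollaries

By Proposition 6.2, the following two theorems apply to the separable simple unital infinite-dimensional algebra $B$.

* **Realization of ranks** [Th]. Every lower semicontinuous affine function from the normalized 2-quasitraces of $B$ to $(0,\infty]$ has the form $\sigma\mapsto d_\sigma(c)$ for some $c\in(B\otimes\mathbb K)_+$.
* **Weak cancellation** [RW, Theorem 4.3]. If $x+[c]\le y+[(c-\delta)_+]$ in $\operatorname{Cu}(B)$ for some $\delta>0$, then $x\le y$.

**Proof of Theorem A(2).** For $x\in\operatorname{Cu}(B)$, let $\hat x$ be its rank function on $T(B)$. Every Cuntz class is the supremum of an increasing sequence of classes from matrix algebras over $B$. So Proposition 5.2 for the algebras $M_n(B)$, together with compactness of $T(B)$, gives
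$$\sup\hat x<\inf\hat y\ \Longrightarrow\ x\le y.\tag{7.1}$$

Suppose now only that $\hat x(\tau)<\hat y(\tau)$ for every $\tau$. We show $x\le y$. We may assume $x=[a]$ with $a\in M_n(B)_+$. Given $\varepsilon>0$, choose a positive contraction $f\in C^*(a)$ that acts as a unit on $(a-\varepsilon)_+$. Put $f_0=\sum_if_{ii}\in B$. Then $0\le f_0\le n$ and
$$d_\tau((a-\varepsilon)_+)\le\tau(f_0)<\hat y(\tau).$$
By lower semicontinuity, there is $\gamma>0$ with $\tau(f_0)+2\gamma\le\hat y(\tau)$ for all $\tau$.

Choose $c$ with $d_\sigma(c)=\sigma(n+1-f_0)$ for all normalized quasitraces $\sigma$. This rank function is continuous. So by compactness there is $\delta>0$ with $d_\tau((c-\delta)_+)\ge d_\tau(c)-\gamma$ for all $\tau\in T(B)$. Now (7.1) gives
$$[(a-\varepsilon)_+]+[c]\le y+[(c-\delta)_+],$$
because the left side has rank at most $n+1$ and the right side has rank at least $n+1+\gamma$. Weak cancellation gives $[(a-\varepsilon)_+]\le y$. Hence $x\le y$, and $B$ has strict comparison by traces.

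It remains to prove pureness. Recall that $\hat x'$ is finite whenever $x'\ll x$. If $(k+1)x\le ky$ with $x\neq0$, then $\hat x'<\hat y$ pointwise for every $x'\ll x$. So $x\le y$, and $\operatorname{Cu}(B)$ is almost unperforated.

Given $x\ne0$ and $k$, choose $y$ with $\hat y=\hat x/(k+\frac12)$. Strict comparison gives $ky'\le x$ for all $y'\ll y$, and hence $ky\le x$. It also gives $x'\le(k+1)y$ for all $x'\ll x$. So $\operatorname{Cu}(B)$ is almost divisible. ∎

**Proof of Corollary B.** The crossed product is simple by Kishimoto's theorem [Ki], and (Z) holds by [Ha]. ∎

**Proof of Corollary C.** (1) A selfless algebra is simple and has a unique trace. Conversely, if the crossed product is simple and has a unique trace, then it has strict comparison by Theorem A. It is then selfless by [Rob2, Theorem 1.1].

An action with the strong averaging property is outer, so its crossed product is simple by [Ki]. The trace is unique by [R1, Corollary 3.2].

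(2) The algebra $C_r^*(H)$ is a reduced twisted crossed product of $C^*_r(N)$ by $H/N$ [Bé]. It is simple by assumption, and so has a unique trace by [BKKO]. Apply (1). ∎
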